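\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\la}{\lambda}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Covariogram of measurable sets and of curved convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The covariogram of a set $A\subset\R^n$ records the volumes of the intersections of $A$ with its translates. Benassi, Bianchi and D'Ercole showed that a planar convex body cannot share its covariogram with non-convex sets of two special kinds. We prove that, in every dimension, a convex body of class $C^2_+$, or with real analytic boundary, is determined by its covariogram among \emph{all measurable sets}, up to translations, point reflections and null sets. The same holds for most convex bodies, in the sense of Baire category.
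\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq2$ and let $\la_n$ be Lebesgue measure in $\R^n$. The \emph{covariogram} of a measurable set $A\subset\R^n$ of finite measure is
\[
g_A(x)=\la_n(A\cap(A+x)),\qquad x\in\R^n .
\]
It does not detect translations, reflections in a point, or changes on a null set. We call two sets \emph{equivalent} if they differ only by these operations. Matheron \cite{Ma} asked whether two convex bodies with the same covariogram must be equivalent. The answer is now known in each dimension.

\begin{theorem}[\cite{AB,B05,LLSY}]
Any two convex bodies in $\R^n$ with equal covariograms are equivalent if $n=2$ or $n=3$. This is false for each $n\geq4$.
\end{theorem}

The planar case is due to Averkov and Bianchi, the case $n=3$ to Liu, Lu, Sun and Yang, and the counterexamples, which are Cartesian products, to Bianchi. There are also positive results valid in every dimension. Goodey, Schneider and Weil \cite{GSW} proved that most convex bodies are determined among convex bodies. Bianchi \cite{B16} proved that two bodies of class $C^{r(n)}_+$ with equal covariograms are equivalent, where $r(n)\ge8$ grows like $n/2$. The survey \cite{B23} describes the subject.

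In all these results the unknown set is assumed to be convex. Some assumption is necessary, because non-equivalent non-convex polygons may have equal covariograms \cite{GGZ}. One would like to know whether convexity has to be assumed for both sets.
\smallskip

\textbf{Recognition problem.} \emph{Let $K$ be a convex body and let $A$ be a measurable set with $g_A=g_K$. Is $A$ convex, up to a null set?}
\smallskip

Benassi, Bianchi and D'Ercole \cite{BBD} gave a positive answer in the plane when $A$ is a regular compact set whose interior has at most two components, and when $A$ is bounded by finitely many disjoint simple polygonal curves. For $n\geq3$ they obtained only necessary conditions for convexity. The Brunn--Minkowski inequality settles the case of a centrally symmetric $K$. We know of no earlier solution for a broad class of non-symmetric bodies when $n\geq 3$.

We solve the problem in every dimension, with no assumption on $A$, when $K$ is curved. Write $S_K$ for the surface area measure of $K$ and $DK=K+(-K)$. Let $\cC$ be the class of convex bodies $K$ such that
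\begin{enumerate}
\item[(C1)] the absolutely continuous part of $S_K$ has an almost everywhere positive density;
\item[(C2)] $S_{DK}$ is absolutely continuous.
\end{enumerate}
This class contains all bodies of class $C^2_+$, all bodies with real analytic boundary, and all $C^{1,1}$ bodies of constant width (Lemma~\ref{examples}).

\begin{theorem}\label{main}
Let $n\geq2$ and $K\in\cC$. If $A\subset\R^n$ is measurable and $g_A=g_K$, then $A$ coincides, up to a null set, with a translate of $K$ or of $-K$.
\end{theorem}

\begin{theorem}\label{generic}
For each $n\geq2$, the convex bodies in $\R^n$ which are determined by their covariogram among all measurable sets, up to equivalence, form a dense $G_\delta$ set with respect to the Hausdorff metric.
\end{theorem}

For the bodies in these theorems it follows that each of the following data determines $K$ among all measurable sets, up to equivalence:
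\begin{enumerate}
\item[P1] the distribution of $X-Y$, where $X$, $Y$ are independent and uniform on $K$;
\item[P2] the modulus of the Fourier transform of $\mathbf 1_K$.
\end{enumerate}
Section~\ref{further} also proves that the determination in Theorem~\ref{main} is stable (Corollary~\ref{stable}), and solves the recognition problem for products of such bodies (Corollary~\ref{products}).

The proof compares $K$ with the closed convex hull $H$ of $A$. Let $\sigma_K$ and $\sigma_H$ be the densities of their surface area measures. The main step, Proposition~\ref{curvature}, produces one number $\theta\in[0,1]$ such that
\begin{equation}\label{key}
\sigma_H(u)\leq\sigma_K(u)^{1-\theta}\,\sigma_K(-u)^{\theta}\qquad\text{for almost every }u\in\Sn .
\end{equation}
If $A$ were known to be convex, a comparison of surface areas would finish the proof. A non-convex set, however, can keep the missing surface area inside $H$. We show instead that \eqref{key} forces $\la_n(H)\leq\la_n(K)=\la_n(A)$. For $n\geq4$ this uses the centered logarithmic Brunn--Minkowski inequality of Liu, Sun and Xiong \cite{LSX}. For $n\leq3$ it is elementary (Remark~\ref{low}).

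Two ideas come from earlier work. Kobayashi \cite{Ko} and Bianchi \cite{B16} showed that the zeros of the Fourier--Laplace transform of a very smooth body are arranged in sheets. One may think of $\theta$ as the proportion of the sheets that are reflected in passing from $K$ to $A$, although our proof does not need the sheets to exist. The factorization and the gradient bound in Lemmas~\ref{factor} and~\ref{lip} are adapted from \cite{LLSY}, where they are proved for two convex bodies. That paper also uses a function on the sphere to describe how $S_K$ and $S_{-K}$ are exchanged.

We do not solve the recognition problem for every convex body. Condition (C1) is needed to prove that $A$ reaches the boundary of $H$ and that $\theta$ does not depend on $u$, and (C2) excludes a singular part of $S_H$.

\section{Definitions, notations and preliminaries}

We write $o$ for the origin, $\cH^{n-1}$ for Hausdorff measure, $du$ for its restriction to $\Sn$, and $s_+=\max\{s,0\}$. On $\Sn$, ``almost everywhere'' and ``in measure'' refer to $du$. A \emph{convex body} is a compact convex set with non-empty interior. For a bounded set $E$ we put $h_E(x)=\sup_{y\in E}x\cdot y$ and $w_E(x)=h_E(x)+h_E(-x)$, for $x\in\R^n$. Our reference for convexity is \cite{Sc}.

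Let $C$ be a convex body. For a Borel set $\omega\subset\Sn$, $S_C(\omega)$ is the $\cH^{n-1}$-measure of the set of points of $\partial C$ with an outer normal in $\omega$. The expansion in mixed area measures shows that
\begin{equation}\label{summand}
S_C\leq S_{C+C'}
\end{equation}
for every convex body $C'$. In particular, (C2) implies that $S_K$ is absolutely continuous.

We call $u\in\Sn$ an \emph{Alexandrov direction} of $C$ if $h_C$ has a second order Taylor expansion at $u$. Almost every $u$ has this property. In such a direction $C$ has a single support point $x_C(u)=\nabla h_C(u)$. Let $R$ be the Hessian of $h_C$ at $u$, restricted to $u^\perp$, and put $\sigma_C(u)=\det R$. The function $\sigma_C$ is the density of the absolutely continuous part of $S_C$; see \cite{Hu,Sc}.

Suppose that $\sigma_C(u)>0$ and let $x=x_C(u)$. For $\xi\in u^\perp$ put $f(\xi)=\inf\{s:x+\xi-su\in C\}$. The Legendre transform of $f$ is $p\mapsto h_C(u+p)-(u+p)\cdot x$, and therefore
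\begin{equation}\label{graph}
f(\xi)=\tfrac12\,\xi\cdot R^{-1}\xi+o(|\xi|^2)\quad\text{as }\xi\to o,\qquad f(\xi)\geq c|\xi|^2\quad\text{for all }\xi\in u^\perp ,
\end{equation}
with $c>0$. The second assertion follows from the first, because $C$ is convex and bounded. Moreover $x-su\in\inte C$ for small $s>0$.

The \emph{Laplace transform} of a bounded measurable set $E$ is the entire function
\[
L_E(\zeta)=\int_Ee^{\zeta\cdot x}\,dx,\qquad\zeta\in\C^n .
\]
An entire function $\alpha$ has \emph{exponential type} if $|\alpha(\zeta)|\leq Me^{m|\zeta|}$ for some $M$ and $m$. We denote its zero divisor by $\dv\alpha$.

We shall use two recent results. The first is translated here from the Fourier to the Laplace variable.

\begin{theorem}[{\cite[Lemma~2.2]{LLSY}}]\label{divisor}
Let $K$ be a convex body and let $Z$ be a divisor, invariant under complex conjugation, with $0\leq Z\leq\dv L_K$. Then $Z$ is the divisor of an entire function of exponential type which is real on $\R^n$ and equals $1$ at $o$.
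\end{theorem}

The second was conjectured for symmetric bodies in \cite{BLYZ}, proved for them in \cite{OA}, and extended to centered bodies in \cite{LSX}.

\begin{theorem}[\cite{LSX}]\label{logBM}
Let $C_0$ and $C_1$ be convex bodies with centroid $o$, let $\theta\in[0,1]$, and let
\[
M=\{x\in\R^n:x\cdot u\leq h_{C_0}(u)^{1-\theta}h_{C_1}(u)^\theta\text{ for all }u\in\Sn\}.
\]
Then $\la_n(M)\geq\la_n(C_0)^{1-\theta}\la_n(C_1)^\theta$.
\end{theorem}

Whenever $g_A=g_K$, we replace $A$ by the set of its points of density one, and we put $H=\cl\conv A$.

\begin{lemma}\label{basic}
Let $K$ be a convex body and let $g_A=g_K$. Then $H$ is a convex body, $DH=DK$, and $\la_n(A)=\la_n(K)$. The set $A$ has finite perimeter, equal to the surface area of $K$. Moreover,
\begin{equation}\label{modulus}
L_A(\zeta)L_A(-\zeta)=L_K(\zeta)L_K(-\zeta),\qquad\zeta\in\C^n .
\end{equation}
\end{lemma}

\begin{proof}
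If $a,a'\in A$, then $a$ has density one for both $A$ and $A+a-a'$, so $g_A(a-a')>0$. Hence $A+(-A)=\{g_A>0\}=\inte DK$. Thus $A$ is bounded and $w_H=w_K$, that is, $DH=DK$. The volumes agree because $g_A(o)=g_K(o)$. By Galerne's theorem \cite{Ga}, a set of finite measure has finite perimeter exactly when its covariogram is Lipschitz, and the covariogram determines the perimeter. Finally, \eqref{modulus} is the Laplace transform of the identity $g_A=g_K$.
\end{proof}

\begin{lemma}\label{examples}
A convex body $K$ belongs to $\cC$ in each of the following cases.
\begin{enumerate}
\item Some ball is a Minkowski summand of $K$, and $K$ is a summand of some ball. This includes the bodies of class $C^2_+$ and the $C^{1,1}$ bodies of constant width.
\item The boundary of $K$ is a real analytic hypersurface.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $DK$ is also a summand of a ball, and (C1) and (C2) follow from \eqref{summand}. The examples are covered by Blaschke's rolling theorems \cite[Section~3.2]{Sc}.

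In the second case a ball is again a summand of $K$, so (C1) holds. The body is strictly convex and its Gauss map $\nu$ is an analytic homeomorphism. The Gauss curvature vanishes on a proper analytic subset $N$ of $\partial K$, and $\omega=\nu(N)\cup(-\nu(N))$ is a closed subanalytic set of dimension at most $n-2$; see \cite{BM}. The map $u\mapsto\nu^{-1}(u)-\nu^{-1}(-u)$ gives the support points of $DK$. It is subanalytic, so the image of $\omega$ has dimension at most $n-2$, and it is locally Lipschitz outside $\omega$. It therefore takes null sets to null sets, which is (C2).
\end{proof}

\section{The Laplace transform along a line}

Put $\kappa=(n+1)/2$ and $c_n=(2\pi)^{-(n-1)/2}$. For a bounded measurable set $E$, $u\in\Sn$ and $y\in\R^n$, define
\[
F^E_{u,y}(z)=c_n\,z^\kappa e^{-zh_E(u)}L_E(zu+y),\qquad\re z\geq0,
\]
using the principal branch of $z^\kappa$. We study this function first on the real axis and then on the imaginary axis.

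\begin{lemma}\label{laplace}
If $u$ is an Alexandrov direction of a convex body $C$, then
\[
\lim_{t\to+\infty}F^C_{u,y}(t)=\sigma_C(u)^{1/2}\,e^{y\cdot x_C(u)} .
\]
\end{lemma}

\begin{proof}
Assume $\sigma_C(u)>0$, and write the points of $C$ as $x_C(u)+t^{-1/2}\xi-t^{-1}su$. The Jacobian is $t^{-\kappa}$. By \eqref{graph} and dominated convergence, the limit is
\[
c_n\,e^{y\cdot x_C(u)}\int_{u^\perp}\int_{\xi\cdot R^{-1}\xi/2}^\infty e^{-s}\,ds\,d\xi=e^{y\cdot x_C(u)}(\det R)^{1/2}.
\]
If $\sigma_C(u)=0$, let $B$ be the unit ball. The inclusion $C+\epsilon u\subset C+\epsilon B$ gives $\limsup F^C_{u,o}(t)\leq\det(R+\epsilon I)^{1/2}$ for each $\epsilon>0$. Hence the limit is $0$ for $y=o$, and also for every $y$, since $e^{y\cdot x}$ is bounded on $C$.
\end{proof}

The next lemma says that $A$ fills its convex hull near almost every support point. Here it is essential that $\mathbf 1_A$ takes only the values $0$ and $1$.

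\begin{lemma}\label{touch}
Let $K$ satisfy {\rm(C1)} and let $g_A=g_K$. For almost every $u\in\Sn$,
\[
\lim_{t\to+\infty}F^A_{u,o}(t)=\sigma_H(u)^{1/2}>0 .
\]
\end{lemma}

\begin{proof}
Since $A\subset H$ and $h_A=h_H$, Lemma~\ref{laplace} gives $\limsup F^A_{\pm u,o}(t)\leq\sigma_H(\pm u)^{1/2}$ for almost every $u$. By Lemma~\ref{basic},
\[
F^A_{u,o}(t)F^A_{-u,o}(t)=F^K_{u,o}(t)F^K_{-u,o}(t)\longrightarrow\big(\sigma_K(u)\sigma_K(-u)\big)^{1/2}>0 .
\]
Thus $\liminf F^A_{u,o}(t)>0$ and $\sigma_H(u)>0$ almost everywhere. It remains to prove that the only possible limit points of $F^A_{u,o}(t)$ are $0$ and $\sigma_H(u)^{1/2}$.

Let $\mu$ be the restriction to $\inte H$ of the perimeter measure of $A$. It is finite and $\mu(\partial H)=0$. The density theorem \cite[Theorem~2.56]{AFP} implies
\begin{equation}\label{density}
\mu(B(x,r))=o(r^{n-1})\qquad\text{as }r\to0
\end{equation}
for $\cH^{n-1}$-almost every $x\in\partial H$. The Alexandrov directions $u$ for which \eqref{density} fails at $x_H(u)$ form an $S_H$-null set. This set is also $du$-null, because $\sigma_H>0$ almost everywhere.

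Fix an Alexandrov direction $u$ with $\sigma_H(u)>0$ such that \eqref{density} holds at $x=x_H(u)$, and let $f$ be as in \eqref{graph}, for $C=H$. Fix $\rho>0$ and put $r=\rho t^{-1/2}$. For large $t$ the set
\[
\Omega=\{x+\xi-su:\ \xi\in u^\perp,\ |\xi|<r,\ f(\xi)<s<2r\}
\]
lies in $\inte H\cap B(x,3r)$ and contains the cylinder $Q$ given by $|\xi|<r$, $r<s<2r$. By the Poincar\'e inequality in $Q$, there is $j_t\in\{0,1\}$ with
\[
\int_Q|\mathbf 1_A-j_t|\leq\text{const}\cdot r\,\mu(Q)=o(r^n).
\]
By slicing \cite[Section~3.11]{AFP}, the set of $\xi$ for which $\mathbf 1_A$ is not essentially constant on the segment $f(\xi)<s<2r$ has measure at most $\mu(\Omega)=o(r^{n-1})$. Together these facts show that $\mathbf 1_A=j_t$ almost everywhere on this segment, for all $\xi$ outside a set of measure $o(r^{n-1})$. Consequently
\[
\int_\Omega|\mathbf 1_A-j_t|\,e^{-ts}\,d\xi\,ds=o(r^{n-1}/t)=o(t^{-\kappa}).
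\]
By \eqref{graph}, the integral of $e^{-ts}$ over $H\setminus\Omega$ is at most
\[
t^{-\kappa}\int_{|\xi|\geq\rho}e^{-c|\xi|^2}d\xi+\la_n(H)\,e^{-2\rho\sqrt t}.
\]
Hence $\limsup|F^A_{u,o}(t)-j_tF^H_{u,o}(t)|$ is bounded by a quantity which tends to $0$ as $\rho\to\infty$. Lemma~\ref{laplace} completes the proof.
\end{proof}

For $t>0$ and a function $\phi$ on the imaginary axis, let
\[
P_t[\phi]=\frac1\pi\int_{\R}\phi(i\tau)\,\frac{t\,d\tau}{t^2+\tau^2}.
\]
This is an average with respect to a dilated probability density. So if $\phi(i\tau)$ agrees on each of the half-lines $\tau>0$ and $\tau<0$ with a continuous periodic function, and the two functions have the same mean, then $P_t[\phi]$ tends to that mean as $t\to\infty$.

\begin{lemma}\label{halfplane}
Let $N$ be an entire function of one variable and of exponential type. Assume that $N$ is bounded on the imaginary axis and that $e^{-mt}N(t)$ is bounded for $t\geq0$, where $m\in\R$. Put $F(z)=z^\kappa e^{-mz}N(z)$. Then $\log|F(t)|\leq P_t[\log|F|]$ for $t>0$. If $P_t[|F|]<\infty$, then $F(t)=P_t[F]$.
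\end{lemma}

\begin{proof}
By the Phragm\'en--Lindel\"of principle \cite[Lecture~6]{Le}, $e^{-mz}N(z)$ is bounded in $\re z\geq0$. For $\epsilon>0$ the function $F(z)(1+\epsilon z)^{-\kappa}$ is then bounded there, so it satisfies both conclusions. Now let $\epsilon\to0$, using $|1+i\epsilon\tau|\geq1$.
\end{proof}

On the imaginary axis, the transform of a very smooth body is asymptotic to a sum of two terms, one for each support point \cite{He}. We prove a mean square version which needs no smoothness. The computation of the total energy is of the kind found in \cite{Da}.

\begin{lemma}\label{mean}
Let $K\in\cC$ and $y\in\R^n$, and put $a(u)=\sigma_K(u)^{1/2}e^{y\cdot x_K(u)}$. Then, as $t\to\infty$,
\[
\Big(P_t\big[\log|F^K_{u,y}|\big]-\log\max\{a(u),a(-u)\}\Big)_+\longrightarrow0\qquad\text{in measure on }\Sn .
\]
\end{lemma}

\begin{proof}
Write $F_u=F^K_{u,y}$, $k(x)=e^{y\cdot x}\mathbf 1_K(x)$ and $\widehat k(\xi)=L_K(i\xi+y)$. Since $S_K$ is absolutely continuous,
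\[
I:=\int_{\partial K}e^{2y\cdot x}\,d\cH^{n-1}(x)=\int_{\Sn}a(u)^2\,du .
\]
Let $G$ be the radial probability density on $\R^n$ with Fourier transform $(1+|\xi|^2)^{-1}$. Its one-dimensional marginals are $e^{-|s|}/2$, so $\int G(v)|v\cdot\nu|\,dv=1$ for each unit vector $\nu$. Polar coordinates and Plancherel's theorem give
\[
\int_{\Sn}P_t[|F_u|^2]\,du=\frac{2tc_n^2}{\pi}\int_{\R^n}\frac{|\xi|^2\,|\widehat k(\xi)|^2}{t^2+|\xi|^2}\,d\xi
=2\int_{\R^n}G(v)\;t\,\|k(\cdot+v/t)-k\|_2^2\,dv .
\]
Integrating along the lines parallel to $v$, one sees that $t\|k(\cdot+v/t)-k\|_2^2$ is bounded by a constant times $|v|$, and that it tends to $\int_{\partial K}e^{2y\cdot x}|v\cdot\nu(x)|\,d\cH^{n-1}(x)$, where $\nu$ is the outer normal. Thus the left-hand side is finite, and
\begin{equation}\label{energy}
\lim_{t\to\infty}\int_{\Sn}P_t[|F_u|^2]\,du=2I .
\end{equation}

Put $e_u(i\tau)=\exp(i\pi\kappa\sgn\tau-i\tau w_K(u))$. The definition of $F_u$ gives $F_u(i\tau)=e_u(i\tau)F_{-u}(-i\tau)$. By Lemma~\ref{halfplane}, for almost every $u$ we have $P_t[F_u]=F_u(t)$ and $P_t[F_u\overline{e_u}]=F_{-u}(t)$. With $E_u=a(u)+a(-u)e_u$, it follows that
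\begin{align*}
P_t[|F_u-E_u|^2]={}&P_t[|F_u|^2]-2a(u)F_u(t)-2a(-u)F_{-u}(t)\\
&+a(u)^2+a(-u)^2+2a(u)a(-u)\re P_t[e_u].
\end{align*}
We integrate over $\Sn$. Since $F_u(t)>0$, Lemma~\ref{laplace} and Fatou's lemma give $\liminf\int a(u)F_u(t)\,du\geq I$. The integral of the last term tends to $0$, because $|P_t[e_u]|\leq 1$ and $P_t[e_u]\to0$. By \eqref{energy},
\[
\limsup_{t\to\infty}\int_{\Sn}P_t[|F_u-E_u|^2]\,du\leq2I-4I+2I=0 .
\]

Every sequence of values of $t$ tending to infinity therefore has a subsequence along which $P_t[|F_u-E_u|]\to0$ for almost every $u$. For $\epsilon>0$ we have $\log|F_u|\leq\log(|E_u|+\epsilon)+|F_u-E_u|/\epsilon$. Along the subsequence, and for those $u$,
\[
\limsup P_t[\log|F_u|]\leq\frac1{2\pi}\int_0^{2\pi}\log\big(|a(u)+a(-u)e^{is}|+\epsilon\big)\,ds .
\]
By Jensen's formula the right-hand side decreases to $\log\max\{a(u),a(-u)\}$ as $\epsilon\downarrow0$. This proves the lemma.
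\end{proof}

\section{Comparison between the convex body and the convex hull}

Throughout this section $K$ is a convex body, $g_A=g_K$ and $H=\cl\conv A$. We use the following consequence of Hadamard's theorem. If two entire functions of exponential type have the same divisor and do not vanish at $o$, then their quotient is the exponential of an affine function. Indeed, the logarithm of the quotient is entire, and it is affine on each complex line through $o$.

\begin{lemma}\label{factor}
After a translation of $A$, there are entire functions $\alpha$ and $\beta$ of exponential type, positive on $\R^n$, such that $\beta(o)=1$ and
\[
L_K(\zeta)=\alpha(\zeta)\beta(\zeta),\qquad L_A(\zeta)=\alpha(\zeta)\beta(-\zeta).
\]
\end{lemma}

\begin{proof}
For an irreducible hypersurface $Y\subset\C^n$, let $p_Y$ and $q_Y$ be the orders of vanishing of $L_K$ and $L_A$ along $Y$. By \eqref{modulus}, $q_Y-p_Y=p_{-Y}-q_{-Y}$. Put
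\[
Z_1=\sum_Y\min\{p_Y,q_Y\}\,Y,\qquad Z_2=\sum_Y(p_Y-q_Y)_+\,Y .
\]
Then $\dv L_K=Z_1+Z_2$, while $\dv L_A$ is the sum of $Z_1$ and the image of $Z_2$ under $\zeta\mapsto-\zeta$. Both $Z_1$ and $Z_2$ are invariant under conjugation. Let $\alpha$ and $\beta$ be the functions associated with them by Theorem~\ref{divisor}. The two required identities hold up to exponentials of real affine functions. We absorb the first exponential in $\alpha$. The second then equals $1$ at $o$, since $L_A(o)=L_K(o)$, and a translation of $A$ removes it. Finally, $\alpha\beta>0$ on $\R^n$ and $\beta(o)=1$, so both factors are positive there.
\end{proof}

\begin{lemma}\label{lip}
The functions $\log\alpha$ and $\log\beta$ are Lipschitz on $\R^n$.
\end{lemma}

\begin{proof}
Let $\eta\in\R^n$ and $v\in\Sn$, and put $N(z)=\alpha(\eta+zv)\beta(\eta-zv)$. This function has exponential type at most a constant $m$ independent of $\eta$ and $v$. Since $\beta$ is real on $\R^n$,
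\[
|N(i\tau)|=|L_K(\eta+i\tau v)|\leq L_K(\eta)=N(0).
\]
The Phragm\'en--Lindel\"of principle gives $N(s)\leq N(0)e^{m|s|}$ for real $s$. Differentiating at $s=0$ we get $|\nabla\log\alpha-\nabla\log\beta|\leq m$. On the other hand, $\nabla\log\alpha+\nabla\log\beta=\nabla\log L_K$ takes values in $K$.
\end{proof}

\begin{proposition}\label{curvature}
If $K\in\cC$, there is a constant $\theta\in[0,1]$ for which \eqref{key} holds.
\end{proposition}

\begin{proof}
Write $w=w_K$ and $b=\log\beta$. For almost every $u\in\Sn$ define
\[
\gamma(u)=\frac12\log\frac{\sigma_H(u)}{\sigma_K(u)},\qquad
\ell(u)=\frac12\log\frac{\sigma_K(-u)}{\sigma_K(u)},\qquad
d(u)=x_K(u)-x_K(-u).
\]
These are finite by (C1) and Lemma~\ref{touch}. We extend them to $\R^n\setminus\{o\}$ as functions homogeneous of degree $0$. Then $d=\nabla w\neq o$, and \eqref{key} reads $\gamma\leq\theta\ell$.

\emph{Step 1: an inequality on the lines $zu+y$.} Fix $y\in\R^n$ and $u\in\Sn$, and consider
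\[
N(z)=\alpha(zu+y)\,\beta(-zu+y).
\]
Since $\beta$ is real on $\R^n$, we have $|N(i\tau)|=|L_K(i\tau u+y)|$. By Lemma~\ref{lip}, $N(t)$ is at most a constant times $\alpha(tu)\beta(-tu)=L_A(tu)$, so $e^{-th_H(u)}N(t)$ is bounded for $t\geq0$. Lemma~\ref{halfplane}, with $m=h_H(u)$, yields
\begin{equation}\label{sub}
\log\big(c_nt^\kappa e^{-th_H(u)}N(t)\big)\leq P_t\big[\log|F^K_{u,y}|\big].
\end{equation}
Put
\[
\Delta_y(\eta)=b(\eta+y)-b(\eta)-b(-\eta+y)+b(-\eta),\qquad\eta\in\R^n .
\]
Lemma~\ref{factor} gives
\[
N(t)=L_A(tu)\,\frac{L_K(tu+y)}{L_K(tu)}\,e^{-\Delta_y(tu)},
\]
so that \eqref{sub} becomes
\[
\Delta_y(tu)\geq\log F^A_{u,o}(t)+\log\frac{F^K_{u,y}(t)}{F^K_{u,o}(t)}-P_t\big[\log|F^K_{u,y}|\big].
\]
By Lemmas~\ref{touch} and~\ref{laplace}, the first two terms on the right tend almost everywhere to $\frac12\log\sigma_H(u)$ and $y\cdot x_K(u)$. The last term is controlled by Lemma~\ref{mean}, in which
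\[
\log\max\{a(u),a(-u)\}=\tfrac12\log\sigma_K(u)+y\cdot x_K(u)+\big(\ell(u)-y\cdot d(u)\big)_+ .
\]
With $m_y=\gamma-(\ell-y\cdot d)_+$, we conclude that
\begin{equation}\label{inmeasure}
\big(m_y(u)-\Delta_y(tu)\big)_+\longrightarrow0\qquad\text{in measure on $\Sn$, as }t\to\infty .
\end{equation}

\emph{Step 2: a scaling limit.} The functions $\eta\mapsto b(T\eta)/T$ are uniformly Lipschitz and vanish at $o$. Choose $T_j\to\infty$ such that $b_j(\eta)=b(T_j\eta)/T_j$ converges locally uniformly to a Lipschitz function $\psi$, and let $\phi(\eta)=\psi(\eta)+\psi(-\eta)$. For every $y$,
\[
\Delta_y(T_j\eta)=\frac{b_j(\eta+y/T_j)-b_j(\eta)}{1/T_j}-\frac{b_j(-\eta+y/T_j)-b_j(-\eta)}{1/T_j}.
\]
These functions of $\eta$ are uniformly bounded and converge to $y\cdot\nabla\phi$ in the sense of distributions, hence weakly$^*$ in $L^\infty(\R^n)$.

By \eqref{inmeasure} and polar coordinates, $(m_y(\eta)-\Delta_y(T_j\eta))_+$ tends to $0$ in measure on bounded subsets of $\R^n$. It therefore tends to $0$ in $L^1$ on each bounded set on which $m_y$ is bounded. It follows that $y\cdot\nabla\phi\geq m_y$ almost everywhere. We apply this to a countable dense set of vectors $y$ and use continuity in $y$. For almost every $\eta$ we obtain
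\begin{equation}\label{ally}
\gamma(\eta)-y\cdot\nabla\phi(\eta)\leq\big(\ell(\eta)-y\cdot\nabla w(\eta)\big)_+\qquad\text{for all }y\in\R^n .
\end{equation}

Fix such an $\eta$. The right-hand side of \eqref{ally} is constant on the hyperplane $\nabla w(\eta)^\perp$. The left-hand side is affine in $y$ and bounded above there, so $\nabla\phi(\eta)=\vartheta(\eta)\nabla w(\eta)$ for some real $\vartheta(\eta)$. Now \eqref{ally} says that $\gamma-\vartheta s\leq(\ell-s)_+$ for all $s\in\R$. Letting $s\to\pm\infty$, and then choosing $s=\ell$, we find that almost everywhere
\begin{equation}\label{vartheta}
\nabla\phi=\vartheta\,\nabla w,\qquad0\leq\vartheta\leq1,\qquad\gamma\leq\vartheta\,\ell .
\end{equation}

\emph{Step 3: the exponent is independent of the direction.} The map $(r,u)\mapsto ru/w(u)$ is a locally bi-Lipschitz bijection from $(0,\infty)\times\Sn$ onto $\R^n\setminus\{o\}$, and in these coordinates $w=r$. By the chain rule and \eqref{vartheta}, the locally Lipschitz function $\phi(ru/w(u))$ has, almost everywhere, gradient zero with respect to $u$ and derivative $\vartheta$ with respect to $r$. Since $\Sn$ is connected, it is a function $\Theta(r)$ of $r$ alone, and $\vartheta=\Theta'(r)$ almost everywhere. By Fubini's theorem we can choose $r$ such that \eqref{vartheta} holds at $ru/w(u)$, with $\vartheta=\Theta'(r)$, for almost every $u$. The number $\theta=\Theta'(r)$ has the required property, because $\gamma$ and $\ell$ depend only on the direction.
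\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{summand} and Lemma~\ref{basic}, $S_H\leq S_{DH}=S_{DK}$. So (C2) implies $S_H=\sigma_H\,du$, and likewise $S_K=\sigma_K\,du$. Let $\theta$ be as in Proposition~\ref{curvature}.

Translate $K$ so that its centroid is $o$. This does not change $\sigma_K$. Let $M$ be the body of Theorem~\ref{logBM} for $C_0=K$ and $C_1=-K$. Then $\la_n(M)\geq\la_n(K)$ and $h_M(u)\leq h_K(u)^{1-\theta}h_K(-u)^\theta$. Minkowski's first inequality, \eqref{key} and H\"older's inequality give
\begin{align*}
n\,\la_n(H)^{\frac{n-1}n}\la_n(K)^{\frac1n}
&\leq\int_{\Sn}h_M(u)\,\sigma_H(u)\,du\\
&\leq\int_{\Sn}\big(h_K(u)\sigma_K(u)\big)^{1-\theta}\big(h_K(-u)\sigma_K(-u)\big)^\theta\,du\\
&\leq\int_{\Sn}h_K(u)\,\sigma_K(u)\,du=n\,\la_n(K).
\end{align*}
Thus $\la_n(H)\leq\la_n(K)=\la_n(A)$. Since $A\subset H$, the set $A$ coincides with the convex body $H$ up to a null set.

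By Lemma~\ref{basic}, $H$ and $K$ now have the same surface area. Hence the first and the last term in
\begin{equation}\label{amgm}
\sigma_H(u)\leq\sigma_K(u)^{1-\theta}\sigma_K(-u)^\theta\leq(1-\theta)\,\sigma_K(u)+\theta\,\sigma_K(-u)
\end{equation}
have the same integral, and equality holds almost everywhere. If $\theta=0$, then $S_H=S_K$. If $\theta=1$, then $S_H=S_{-K}$. If $0<\theta<1$, equality in the second inequality forces $\sigma_K(u)=\sigma_K(-u)$, and again $S_H=S_K$. By Minkowski's uniqueness theorem \cite[Theorem~8.1.1]{Sc}, $H$ is a translate of $K$ or of $-K$.
\end{proof}

\begin{remark}\label{low}
Theorem~\ref{logBM} is not needed when $n\leq3$. If $n=2$, the identity $DH=DK$ implies that $H$ and $K$ have equal perimeters. Equality then holds in \eqref{amgm}, so $H$ is a translate of $\pm K$, and $\la_2(H)=\la_2(A)$. If $n=3$, expanding $\la_3(DC)$ in mixed volumes gives
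\[
\int_{\mathbb S^2}w_C\,dS_C=2\la_3(C)+\tfrac12\la_3(DC)
\]
for every convex body $C$. Integrating \eqref{amgm} against the even function $w_H=w_K$ we get $\la_3(H)\leq\la_3(K)$.
\end{remark}

\section{Stability, most convex bodies and products}\label{further}

Let $\delta(A,K)$ be the infimum of $\la_n(A\triangle K')$ over all translates $K'$ of $K$ and of $-K$. It vanishes exactly when $A$ is equivalent to $K$.

\begin{lemma}\label{compact}
Let $K$ be a convex body and let $A_j$ be measurable sets of finite measure such that $g_{A_j}\to g_K$ pointwise. After suitable translations, a subsequence of $\mathbf 1_{A_j}$ converges in $L^1(\R^n)$ to $\mathbf 1_A$, for some set $A$ with $g_A=g_K$.
\end{lemma}

\begin{proof}
Covariograms are continuous and positive definite, so the convergence is locally uniform, by L\'evy's continuity theorem. Since
\[
\|\mathbf 1_{A_j}(\cdot+x)-\mathbf 1_{A_j}\|_1=2\big(g_{A_j}(o)-g_{A_j}(x)\big),
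\]
the functions $\mathbf 1_{A_j}$ are equicontinuous in $L^1$. Moreover,
\[
\int_{A_j}\la_n\big(A_j\setminus(x+DK)\big)\,dx=\la_n(A_j)^2-\int_{DK}g_{A_j}\longrightarrow\la_n(K)^2-\int_{DK}g_K=0 .
\]
We may therefore translate $A_j$ so that $\la_n(A_j\setminus DK)\to0$. The Kolmogorov--Riesz theorem gives a convergent subsequence. Its limit is a characteristic function, and covariograms pass to the limit under $L^1$ convergence of sets.
\end{proof}

Together with Theorem~\ref{main}, the lemma gives the following statement.

\begin{corollary}\label{stable}
If $K\in\cC$ and $g_{A_j}\to g_K$ pointwise, for measurable sets $A_j$ of finite measure, then $\delta(A_j,K)\to0$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{generic}]
For each positive integer $m$, let $\mathcal X_m$ be the set of convex bodies $K$ for which there is a measurable set $A$ with $g_A=g_K$ and $\delta(A,K)\geq1/m$. We claim that $\mathcal X_m$ is closed in the space of convex bodies. Let $K_j\in\mathcal X_m$ converge to $K$, and let $A_j$ be corresponding sets. Then $g_{A_j}=g_{K_j}\to g_K$. By Lemma~\ref{compact} we may assume that $A_j$ converges in $L^1$ to a set $A$ with $g_A=g_K$. Since
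\[
|\delta(A_j,K_j)-\delta(A,K)|\leq\la_n(A_j\triangle A)+\la_n(K_j\triangle K),
\]
we have $K\in\mathcal X_m$. The bodies determined among all measurable sets form the complement of $\bigcup_m\mathcal X_m$, which is thus a $G_\delta$ set. By Theorem~\ref{main} it contains the dense class of $C^2_+$ bodies.
\end{proof}

The last result shows that, for products of curved bodies, Bianchi's construction in \cite{B05} accounts for all measurable sets with the given covariogram.

\begin{corollary}\label{products}
Let $K=K_1\times\dots\times K_m$, where each convex body $K_i\subset\R^{n_i}$ is centrally symmetric or belongs to $\cC$. If $A$ is measurable and $g_A=g_K$, then $A$ is, up to a null set, a translate of $(\pm K_1)\times\dots\times(\pm K_m)$ for some choice of signs. In particular, $A$ is convex up to a null set.
\end{corollary}

\begin{proof}
Let first $m=1$. If $K\in\cC$, we apply Theorem~\ref{main}. If $K$ is centrally symmetric, the Brunn--Minkowski inequality gives $\la_n(H)\leq2^{-n}\la_n(DH)=\la_n(K)=\la_n(A)$. So equality holds, $A=H$ up to a null set, and $H$ is centrally symmetric with $DH=DK$. Thus $H$ is a translate of $K$.

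By induction it now suffices to prove that $g_A=g_{K_1\times K_2}$, for arbitrary convex bodies $K_1$ and $K_2$, implies $A=A_1\times A_2$ up to a null set, with $g_{A_i}=g_{K_i}$. By \eqref{modulus}, every component of $\dv L_A$ has the form $Y_1\times\C^{n_2}$ or $\C^{n_1}\times Y_2$, with $o\notin Y_i$. Hence $L_A(\zeta_1,\zeta_2)$ and $L_A(\zeta_1,o)L_A(o,\zeta_2)$ have the same divisor. Their quotient is the exponential of an affine function. It is constant on both coordinate subspaces, and therefore constant. So $\mathbf 1_A$ is a multiple of the product of its two marginals, and $A=A_1\times A_2$ up to a null set.

It follows that $g_{A_1}=c\,g_{K_1}$ for some $c>0$. Evaluating at $o$ and integrating give $\la_{n_1}(A_1)=c\la_{n_1}(K_1)$ and $\la_{n_1}(A_1)^2=c\la_{n_1}(K_1)^2$. Thus $c=1$, and the same argument applies to $A_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

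\bibitem{AB} G. Averkov and G. Bianchi, Confirmation of Matheron's conjecture on the covariogram of a planar convex body, \emph{J. Eur. Math. Soc.} 11 (2009), 1187--1202.

\bibitem{BBD} C. Benassi, G. Bianchi and G. D'Ercole, Covariogram of non-convex sets, \emph{Mathematika} 56 (2010), 267--284.

\bibitem{B05} G. Bianchi, Matheron's conjecture for the covariogram problem, \emph{J. London Math. Soc.} 71 (2005), 203--220.

\bibitem{B16} G. Bianchi, The covariogram and Fourier--Laplace transform in $\C^n$, \emph{Proc. London Math. Soc.} 113 (2016), 1--23.

\bibitem{B23} G. Bianchi, The covariogram problem, in \emph{Harmonic Analysis and Convexity}, De Gruyter, 2023, 37--82.

\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, The log-Brunn--Minkowski inequality, \emph{Adv. Math.} 231 (2012), 1974--1997.

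\bibitem{Da} J. D\'avila, On an open question about functions of bounded variation, \emph{Calc. Var. Partial Differential Equations} 15 (2002), 519--527.

\bibitem{Ga} B. Galerne, Computation of the perimeter of measurable sets via their covariogram. Applications to random sets, \emph{Image Anal. Stereol.} 30 (2011), 39--51.

\bibitem{GGZ} R. J. Gardner, P. Gronchi and C. Zong, Sums, projections, and sections of lattice sets, and the discrete covariogram, \emph{Discrete Comput. Geom.} 34 (2005), 391--409.

\bibitem{GSW} P. Goodey, R. Schneider and W. Weil, On the determination of convex bodies by projection functions, \emph{Bull. London Math. Soc.} 29 (1997), 82--88.

\bibitem{He} C. S. Herz, Fourier transforms related to convex sets, \emph{Ann. of Math.} 75 (1962), 81--92.

\bibitem{Hu} D. Hug, Curvature relations and affine surface area for a general convex body and its polar, \emph{Results Math.} 29 (1996), 233--248.

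\bibitem{Ko} T. Kobayashi, Asymptotic behaviour of the null variety for a convex domain in a non-positively curved space form, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 36 (1989), 389--478.

\bibitem{Le} B. Ya. Levin, \emph{Lectures on Entire Functions}, American Mathematical Society, 1996.

\bibitem{LLSY} Y. Liu, X. Lu, Q. Sun and K. Yang, A solution to the covariogram problem in $\R^3$, arXiv:2612.06120.

\bibitem{LSX} Y. Liu, Q. Sun and G. Xiong, The centered logarithmic Brunn--Minkowski inequality, arXiv:2610.10152.

\bibitem{Ma} G. Matheron, Le covariogramme g\'eom\'etrique des compacts convexes de $\R^2$, Technical report N-2/86/G, Centre de G\'eostatistique, \'Ecole des Mines de Paris, 1986.

\bibitem{OA} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint, September 2026, github.com/openai/math.

\bibitem{Sc} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

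\end{thebibliography}
\end{document}
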